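\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\def\cA{\mathcal A}\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cI{\mathcal I}
\def\cJ{\mathcal J}\def\cK{\mathcal K}\def\cM{\mathcal M}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\Sp{\mathbb S}\def\B{\mathbb B}
\def\p{\partial}\def\ve{\varepsilon}\def\ls{\lesssim}\def\gs{\gtrsim}
\def\la{\lambda}\def\ka{\kappa}\def\te{\theta}\def\vt{\vartheta}\def\tP{\widetilde P}
\newcommand{\w}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Global regularity for 2-D wave maps with small energy\\ in exterior and bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hou, Yin and Yuan (arXiv:2501.18646) proved global existence for the 2-D wave maps equation outside a star-shaped obstacle, for compactly supported data that are small in $H^{85}\times H^{84}$. We show that for maps into a sphere it is enough for the energy to be small. The result holds in every planar domain with smooth compact boundary, with Dirichlet or Neumann boundary condition and without symmetry, and the energy threshold does not depend on the domain. This extends Tao's small energy theorem from the plane to domains with curved boundary. The proof rests on bilinear estimates for a Lipschitz metric, which are obtained by an energy method and need no parametrix.
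\end{abstract}

\tableofcontents

\section{Introduction}

Let $\cK\subset\R^2$ be a domain with smooth compact boundary. Thus $\cK$ is bounded or is the exterior of finitely many obstacles. Let $\Sp^M\subset\R^{M+1}$ be the unit sphere and fix $p\in\Sp^M$. A wave map $u:\R\times\cK\to\Sp^M$ is a critical point of $\int Q_0(u,u)\,dtdx$, where $Q_0(f,g)=\p_tf\cdot\p_tg-\nabla f\cdot\nabla g$. We study the initial boundary value problem
\begin{equation}\label{WM}
\left\{\begin{aligned}
&(\p_t^2-\Delta)u=-Q_0(u,u)u&&\text{in }(0,\infty)\times\cK,\\
&u=p\ \text{ (Dirichlet)}\quad\text{or}\quad\p_{\mathbf n}u=0\ \text{ (Neumann)}&&\text{on }(0,\infty)\times\p\cK,\\
&(u,\p_tu)(0,x)=(u_0,u_1)(x)&&\text{in }\cK,
\end{aligned}\right.
\end{equation}
where $|u_0|=1$ and $u_0\cdot u_1=0$. The energy $E=\frac12\int_\cK(|\p_tu|^2+|\nabla u|^2)dx$ is conserved and is invariant under dilations. We prove the following.

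\begin{theorem}\label{thm1}
There is $\ve_0>0$, depending only on $M$, with the following property. Let $k\ge3$, and let $(u_0-p,u_1)\in H^k(\cK)\times H^{k-1}(\cK)$ satisfy the compatibility conditions for \eqref{WM}. If $E\le\ve_0^2$, then \eqref{WM} has a unique global solution with $u-p\in\bigcap_{j=0}^kC^j([0,\infty),H^{k-j}(\cK))$. Moreover,
\begin{equation}\label{growth}
\|\p u(t)\|_{H^2(\cK)}\le\exp(Ce^{Ct}),
\end{equation}
where $C$ depends on $\cK$ and on the data.
\end{theorem}

\begin{remark}
The compatibility conditions concern the functions $\p_t^j(u-p)|_{t=0}$ computed from the equation. In the Dirichlet case they vanish on $\p\cK$ for $j\le k-1$, and in the Neumann case their normal derivatives vanish for $j\le k-2$. We use the standard local theory for semilinear problems: there is a unique local solution, it stays on $\Sp^M$, and it continues as long as $\p u$ is bounded.
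\end{remark}

\begin{remark}
In \cite{HYY} the obstacle is star-shaped, and the data have fixed compact support and are small in $H^{85}\times H^{84}$. In Theorem \ref{thm1} the obstacles may trap rays, the domain may be bounded, and all norms above the energy may be arbitrarily large. On the other hand, \cite{HYY} treats general cubic null form systems and proves decay. We treat sphere targets only and make no claim about decay.
\end{remark}

\begin{remark}
For $M\ge2$ the smallness of $E$ cannot be dropped. By finite speed of propagation, the blowup solutions of \cite{RS,RR} can be placed inside any domain. We do not determine the optimal $\ve_0$.
\end{remark}

We recall some earlier work. In the whole plane, the critical problem was solved by Tataru \cite{Tat1} for data small in a Besov space, and by Tao \cite{Tao} for small energy and sphere targets. See \cite{Tat2} for general targets, \cite{CH} for another approach to the Besov result, and \cite{ST,KS} for large energy. The half-plane reduces to \cite{Tao} by reflection. On curved $(1+2)$-dimensional spacetimes, Gavrus, Jao and Tataru \cite{GJT} proved local well-posedness in $H^s$, $s>1$, when $\p^2g\in L^2_tL^\infty_x$. Reflection across a curved boundary gives a metric that is only Lipschitz, so even this subcritical result does not apply to \eqref{WM}.

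In 2-D exterior domains, global existence under null conditions is known for small, smooth, localized data \cite{Kubo,HYY,HYY2}. Large wave maps outside a ball in $\R^3$ have been studied under equivariance \cite{LS,KLLS}. The model for Theorem \ref{thm1} is the energy-critical quintic wave equation in three dimensions, which was solved outside convex obstacles in \cite{SS} and in general domains in \cite{BLP}. Those proofs use Strichartz estimates, which are not sufficient for 2-D wave maps even in the plane. We know of no earlier global regularity result for wave maps that allows a curved boundary and assumes only small energy, without symmetry.

The proof goes as follows. After reflection, as in \cite{BSS}, the wave operator becomes $\rho(x)\p_t^2-\Delta$ with $\rho$ Lipschitz. If the $H^3$ norm is at most $\Lambda$, only $L\approx\log\Lambda$ dyadic frequencies matter. We work on balls of radius at most $1/L$, so that $|\nabla\rho|\le1/L$ after rescaling. In the plane, two waves meeting at angle $\te$ interact with a gain of a power of $\te$. Near a boundary they can meet many times, and our bound has the form
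\[
(\te^{1/10}+L^{-1/2})\times(\text{a sequence that is square summable over dyadic }\te).
\]
The square summability is exactly what is needed to sum over $L$ angles and $L$ frequencies. The outcome is that a second order energy grows by a factor $1+O(E)$ in each time step. There are $O(\log\Lambda)$ steps, and a logarithmic argument in the spirit of \cite{BG} ends the proof.

Several tools are borrowed. The use of the identity $2Q_0(f,g)=\Box(fg)-f\Box g-g\Box f$ together with bilinear $L^2$ estimates goes back to \cite{KM,Tat1}. Modulation is measured by the spectral theorem, as in \cite{BGT}. The div-curl identity in Section \ref{s4} was applied to waves by Zhou and by Wang and Zhou \cite{Z,WZ}; see \cite{PV,IT} for related interaction identities and their use in bootstrap arguments. Frequency envelopes and the gauge transformation are due to Tao \cite{Tao}, see also \cite{Tat2}, and the conservation law for $u\wedge\p u$ is from \cite{Sh}.

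\medskip
\noindent\textbf{Notations:}
\begin{itemize}
\item $z=(t,x)$, $\zeta=(\tau,\xi)$ is its dual variable, $\p=(\p_t,\nabla)$, and $\B_R=\{|z|<R\}$. Functions are real, and vectors are treated by components.
\item $\|\cdot\|$ and $\w{\cdot,\cdot}$ refer to $L^2(\R^3)$, and $\|f\|_0=\|f\|+\|f\|_{L^\infty_tL^2_x}$.
\item Frequencies $\la,\mu,\nu\ge1$, angles $\te,\vt\le1$ and modulations $d$ are dyadic. Arguments of sequences are rounded accordingly.
\item A \emph{$\la$-wave} is a function in $L^2(\R^3)$ with spectrum in $\{1+|\zeta|\approx\la\}$. $P_\la$ is the inhomogeneous spacetime Littlewood--Paley projection. $\tP_\la$ is any smooth multiplier adapted to $\{1+|\zeta|\approx\la\}$; where needed, it equals one on the spectra of the $\la$-waves at hand.
\item The constants in the relations $\approx,\ls,\ll$ between frequencies are enlarged finitely many times and are fixed first. Next we fix a small $\te_0>0$. Constants depending only on these and on $M$ are called \emph{absolute}. Then $\ve$ is taken small, and finally the integer $L$ is taken large. Implied constants are absolute unless we say otherwise.
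\end{itemize}

Section \ref{s2} states the main local estimate and sets up the norms and the bootstrap. Section \ref{s3} contains the multilinear estimates, and Section \ref{s4} the energy estimate for pairs of waves. In Section \ref{s5} we close the bootstrap and prove Theorem \ref{thm1}.

\section{Preliminaries and bootstrap assumptions}\label{s2}

\subsection{Reflection and the main local estimate}\label{s21}

Call $\rho:\R^2\to\R$ \emph{$\delta$-admissible} if $|\rho-1|\le\te_0^2$, $|\nabla\rho|\le\delta$, and there are functions $\rho_\ell$, $\ell\in2^\Z$, with spectrum in $\{|\xi|\le\ell\}$ such that
\begin{equation}\label{adm}
|\nabla\rho_\ell|\le\delta,\qquad\sum_\ell\ell^2|\rho-\rho_\ell|^2\le\delta^2\quad\text{pointwise}.
\end{equation}
In that case $\rho(x_0+r\,\cdot)$ is $r\delta$-admissible for dyadic $r$.

\begin{lemma}\label{l:adm}
Let $f-1$ be supported in $\{|x|\le20,\ x_2\ge0\}$ and sufficiently small in $C^3$. Then $\rho(x)=f(x_1,|x_2|)$ is $1$-admissible.
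\end{lemma}
\begin{proof}
Write $\rho-1=f_0+|x_2|f_1$ with $f_0,f_1$ compactly supported and small in $W^{2,\infty}$. Let $k$ be a radial Schwartz function with integral one and spectrum in the unit disc. Put $k_\ell=\ell^2k(\ell\,\cdot)$ and $\rho_\ell=\rho*(2k_\ell-k_{\ell/2})$. Since $\int|x_2|(2k_\ell-k_{\ell/2})dx=0$, the error made on $|x_2|$ vanishes at $x_2=0$. Taylor's formula gives
\[
\ell|\rho-\rho_\ell|\ls\|f-1\|_{C^3}\big(\min\{\ell,\ell^{-1}\}+\min\{\ell|x_2|,(\ell|x_2|)^{-1}\}\big),
\]
and \eqref{adm} follows.
\end{proof}

Dilations preserve \eqref{WM} and $E$. So we may enlarge $\cK$ until every boundary point has a conformal chart $\Phi$, defined on the half-disc of radius $20$, that is as close as we wish to a rigid motion in $C^{30}$. The constants in the Sobolev and elliptic estimates on $\cK$ are then absolute. In such a chart \eqref{WM} becomes
\begin{equation}\label{eq}
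\Box u=-Q(u,u)u,\qquad\Box:=\rho\p_t^2-\Delta,\qquad Q(f,g):=\rho\,\p_tf\cdot\p_tg-\nabla f\cdot\nabla g,
\end{equation}
with $\rho=|\Phi'|^2$. Extend $\rho$ evenly. By Lemma \ref{l:adm}, it agrees for $|x|\le10$ with a $1$-admissible function. Extend $u$ by $u(t,x_1,-x_2)=Ru(t,x_1,x_2)$, where $R=I$ in the Neumann case and $R=2pp^T-I$ in the Dirichlet case. In the Dirichlet case $\p_2u\perp p$ and, by \eqref{eq}, $\p_2^2u\parallel p$ on $x_2=0$. So in both cases $u$, $\p_2u$ and $\p_2^2u$ have no jump, and the extension is an $H^3$ solution of \eqref{eq}. Note that
\begin{equation}\label{null}
2Q(f,g)=\Box(fg)-f\Box g-g\Box f.
\end{equation}

From now until Section \ref{s54}, all coefficients $\rho$ are $L^{-1}$-admissible. A \emph{local solution} is a nonconstant solution $u\in H^3(\B_4;\Sp^M)$ of \eqref{eq}, for some such $\rho$, satisfying
\[
\int_{z+\B_r}|\p u|^2\le\ve^2r\quad\text{whenever }z+\B_r\subset\B_4,\qquad\|\p^2u\|_{H^1(\B_4)}\le2^{L/10}.
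\]
We write $D=\|\p u\|_{H^1(\B_4)}$. Most of the paper is the proof of the next result.

\begin{theorem}\label{thm2}
If $\ve$ is small and $L\ge L_0(\ve)$, then for every local solution and every $\varphi\in C_0^\infty(\B_1)$,
\begin{equation}\label{local}
\Big|\int\varphi\,\p_tQ(u,u)\,|\p_tu|^2dz\Big|\ls\ve^2D^2\|\varphi\|_{C^{20}}.
\end{equation}
\end{theorem}

\subsection{Modulation norms}

After a Fourier transform in $t$, $\Box$ becomes $-\Delta-\tau^2\rho$. Hence it is self-adjoint on $L^2(\R^3)$. Let $\Pi_{<\sigma}$ and $\Pi_\sigma$ be its spectral projections to $|\Box|<\sigma$ and $\sigma\le|\Box|<2\sigma$. For a $\la$-wave $f$ and $d>0$ put
\begin{gather*}
X_f(d)=d^{1/2}\big\|\min\{1,|\Box|/(\la d)\}f\big\|,\qquad\bar X_f(d)=X_f(d)+\|f\|_0,\\
\|f\|_X=\sup_d\bar X_f(d),\qquad\|f\|_{X^1}=\|f\|+\sum_{1\le d\le\la}X_f(d).
\end{gather*}
For any splitting $f=f'+f''$ we have $X_f(d)\le d^{1/2}\|f''\|+\la^{-1}d^{-1/2}\|\Box f'\|$. An \emph{atom} is a $\la$-wave with $\|f\|\le d^{-1/2}$ and $\|\Box f\|\le\la d^{1/2}$ for some $d\ge1$. Every $\la$-wave with $\|f\|\le\la^{-1/2}$ is a bounded multiple of an atom. We will often use the kernel bound
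\begin{equation}\label{comm0}
\|[\Box,\tP_\la]g\|+\la^{-1}\|[\Box,\tP_\la]g\|_{L^2_tL^\infty_x}\ls L^{-1}\la\|g\|.
\end{equation}
It holds for all $g\in L^2$, because only time frequencies $O(\la)$ contribute.

\begin{lemma}\label{l:mod}
Let $f,g$ be $\la$-waves.

{\rm(a)} For each $d>0$ there is a splitting $f=f'+f''$ into $\la$-waves (the splitting at modulation $d$) with
\[
\|f'\|_0+d^{1/2}\|f''\|+\la^{-1}d^{-1/2}\|\Box f'\|\ls\bar X_f(d).
\]

{\rm(b)} $\|f(\cdot-z)\|_X\ls(1+\la|z|)\|f\|_X$. In particular $\tP_\la$ is bounded on $X$.

{\rm(c)} Atoms are bounded in $X$, and $f$ is a linear combination of atoms whose coefficients have $\ell^1$ norm $O(\|f\|_{X^1})$.

{\rm(d)} $|\w{\Box f,g}|\ls\la\|f\|_X\|g\|_{X^1}$, and $|\w{\Box\Pi_{<\la\mu}f,g}|\ls\la\|f\|\|g\|+\la\sum_{1\le d\le\mu}X_f(d)X_g(d)$.
\end{lemma}
\begin{proof}
In (a) take $f'=0$ if $d<1$, and $f'=\tP_\la\Pi_{<\la d}f$ otherwise. The $L^2$ bounds follow from \eqref{comm0}. Every time interval of length $1/d$ contains a time at which $\|\p f'(t)\|_{L^2_x}\ls\la\bar X_f(d)$, and the energy inequality extends this to all times. The same argument shows that atoms are bounded in $L^\infty_tL^2_x$, and hence in $X$. For (b), translate $f'$ and $f''$ and use $|\nabla\rho|\le1$. For the rest, write $f=\Pi_{<\la}f+\sum_{1\le d<\la}\Pi_{\la d}f+(1-\Pi_{<\la^2})f$. Applying $\tP_\la$ gives (c). The Cauchy--Schwarz inequality gives (d), since $\|\Box f\|\ls\la^{3/2}\bar X_f(\la)$ by (a).
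\end{proof}

\subsection{Sectors and a bilinear norm}

Let $\chi(\zeta)$ be a smooth even cutoff supported in $\{|\zeta|\ge1,\ ||\tau|-|\xi||\le\te_0|\xi|\}$. For $|\zeta|\ge2$ let it be homogeneous of degree zero, and equal to one where $||\tau|-|\xi||\le\te_0|\xi|/2$. Write $f^c$ for the image of $f$ under the multiplier $\chi$. The direction of propagation is $\omega(\zeta)=-\operatorname{sgn}(\tau)\xi/|\xi|$.

Let $\Sigma_\te$ be a set of unit vectors with equal spacing $\approx\te_0\te$, and let $\varphi_\ka(\omega)$, $\ka\in\Sigma_\te$, be a smooth partition of unity at that scale. At frequency $\la$ put $P_\ka=\varphi_\ka(\omega)\chi\tP_\la$ and $f_\ka=P_\ka f$. Separating the signs of $\tau$, we have
\begin{equation}\label{factor}
P_\ka=\textstyle\sum_\pm\varphi_\ka^\pm\chi^\pm.
\end{equation}
Here $\chi^\pm$ is of type $\tP_\la$ and does not depend on $\te$ or $\ka$. The multiplier $\varphi^\pm_\ka$ is purely spatial and is adapted to a $\la\times\la\te$ rectangle, so its kernel is bounded in $L^1$. On the spectrum of $f_\ka$ the sign of $\tau$ is determined by $\xi$. Hence functions of $\omega$ act on $f_\ka$ as spatial multipliers.

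Put $J=|\nabla|\p_t/|\p_t|$ and $\dot f=\sqrt\rho\,\p_tf-Jf$. We write $s(f,g)$ for the bilinear multiplier with symbol $s(\omega,\omega')$. Since $\nabla=-\omega J$,
\begin{equation}\label{Qform}
Q(f,g)=\dot f\sqrt\rho\,\p_tg+Jf\,\dot g+(1-\omega\cdot\omega')(Jf,Jg).
\end{equation}

\begin{lemma}\label{l:sec}
Let $f$ be a $\la$-wave.

{\rm(a)} $\|f-f^c\|\ls d^{-1/2}\bar X_f(d)$ for $d\ls\la$.

{\rm(b)} $\sum_\ka\|[\Box,P_\ka]g\|^2\ls(L^{-1}\la\te^{-1})^2\|g\|^2$ for all $g\in L^2$.

{\rm(c)} Each of $\Box f_\ka$ and $\la\dot f_\ka$ is a sum of two terms $rF_\ka$. Here $|r|\le1$, the spatial spectrum of $F_\ka$ lies in an $O(\la)\times O(\la\te)$ rectangle, and $(\sum_\ka\|F_\ka\|^2)^{1/2}\ls\|\Box f\|+L^{-1}\la\te^{-1}\|f\|$.
\end{lemma}
\begin{proof}
Part (a) is trivial for $\la\ls1$. Otherwise $|\tau^2-|\xi|^2|\gs\te_0\la^2$ on the spectrum of $f-f^c$, while $|\rho-1|\le\te_0^2$. So $\Box$ is elliptic there, and we apply Lemma \ref{l:mod}(a) and \eqref{comm0}.

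For (b), let $\ell$ be a small fixed multiple of $\la\te$ and $r_\ell=\ell(\rho-\rho_\ell)$. Let $\tilde\varphi_\ka^\pm$ be the Fourier restriction to the $\ell$-neighbourhood of the support of $\varphi^\pm_\ka$. The kernel of $\varphi_\ka^\pm$ has first moment $O(1/\ell)$. Writing $\rho=\rho_\ell+r_\ell/\ell$ gives
\begin{equation}\label{comm}
\ell\|[\rho,\varphi^\pm_\ka]g\|_{L^2_x}\ls L^{-1}\|\tilde\varphi^\pm_\ka g\|_{L^2_x}+\|\varphi_\ka^\pm(r_\ell g)\|_{L^2_x}.
\end{equation}
Together with \eqref{comm0} and \eqref{factor}, this proves (b).

For (c) use
\[
(\sqrt\rho|\p_t|+|\nabla|)(\sqrt\rho|\p_t|-|\nabla|)=-\Box+[|\nabla|,\sqrt\rho]|\p_t|.
\]
At time frequency $\approx\la$ the first factor is a positive operator $\gs\la$. By Calder\'on's commutator theorem, $\la\|\dot f_\ka\|\ls\|\Box f_\ka\|+L^{-1}\la\|f_\ka\|$. Now apply (b), and split $\rho$ and $\sqrt\rho$ at frequency $\ell$. The high frequency parts are $O((L\ell)^{-1})$.
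\end{proof}

Call $\ka,\ka'\in\Sigma_\te$ \emph{separated} if $|\ka-\ka'|\ge\te/8$. For a $\mu$-wave $a$ and a $\la$-wave $b$ define
\begin{gather*}
[F,G]^2=\sup_{R>0,\,y\in\R^2}\frac1R\int\!\!\iint_{|x-x'-y|\le R}|F(t,x)|^2|G(t,x')|^2dxdx'dt,\\
m_{a,b}(\te)^2=\te^2\sum_{\ka,\ka'\text{ separated}}[a_\ka,b_{\ka'}]^2,\qquad\varpi(\te)=\te^{1/10}+L^{-1/2},\\
\|m\|_\varpi=\|m/\varpi\|_{\ell^2_\te},\qquad N(a,b)=\sup_{s\in\R}\|m_{a,b(\cdot-s,\cdot)}\|_\varpi.
\end{gather*}
In each argument, $[\cdot,\cdot]$ is a monotone seminorm that is invariant under spatial translations, and $N$ is a seminorm that is invariant under all translations. Neither depends on $\rho$.

A star, as in $m^*_{a,b}$, denotes an average over the time shift $s$ with respect to a probability measure that does not depend on the angle or the sectors. Thus $\|m^*_{a,b}\|_\varpi\le N(a,b)$. By \eqref{factor}, an operator $P_\ka$ inside a bracket can be removed at the cost of a star. Bernstein's inequality across the sector gives
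\begin{equation}\label{triv}
m_{a,b}(\te)\ls(\min\{\mu,\la\}\te^3)^{1/2}\|a\|_0\|b\|.
\end{equation}
The weight $\varpi$ is chosen so that
\begin{equation}\label{l1}
\textstyle\sum_\te m(\te)\ls\|m\|_\varpi\quad\text{for any sum over $O(L)$ angles.}
\end{equation}

\begin{lemma}\label{l:bil}
Let $\mu\ls\la$ and $\nu_*\approx\min\{\mu,\nu\}$.

{\rm(a)} If $F$ has spatial spectrum in an $O(\mu)\times O(\mu\te)$ rectangle, then for every $G$,
\[
\|\tP_\nu(FG)\|\ls(\nu_*\mu\te)^{1/2}\big\|\|F\|_{L^2_x}\|G\|_{L^2_x}\big\|_{L^2_t}.
\]

{\rm(b)} If $s(\omega,\omega')$ is smooth at scale $\te$ and supported in $\te/3\le|\omega-\omega'|\le2\te$, then
\[
\|\tP_\nu s(a^c,b^c)\|\ls\nu_*^{1/2}\te^{-1}m_{a,b}(\te).
\]

{\rm(c)} At any frequency $\la$, $[F,(\sum_{\ka\in\Sigma_\te}|\varphi^\pm_\ka G|^2)^{1/2}]\ls[F,G]$ for all $F,G$.
\end{lemma}
\begin{proof}
(a) If $\nu_*\approx\mu$, put $F$ in $L^\infty_x$. Otherwise use $\|F\|_{L^\infty_\perp L^2_\parallel}\ls(\mu\te)^{1/2}\|F\|_{L^2_x}$ and Bernstein's inequality from $L^1_\parallel$ to $L^2_\parallel$.

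(b) Expand $s$ in a Fourier series on each pair of sectors. It is then enough to bound $\tP_\nu\sum_\ka F_\ka G_{\ka'}$, where $\ka'$ is the image of $\ka$ under a fixed rotation by $O(\te)$, the pair $\ka,\ka'$ is separated, and $F_\ka,G_{\ka'}$ are spatial convolutions of $a_\ka,b_{\ka'}$ with kernels bounded in $L^1$. Divide $\R^2$ into squares $q$ of side $1/\nu_*$. By Bernstein's inequality the square of the norm is at most
\[
C\nu_*^2\int\sum_q\Big(\sum_\ka A_\ka B_{\ka'}\Big)^2dt,
\]
where $A_\ka,B_{\ka'}$ are the $L^2(q)$ norms of spatial averages of $|a_\ka|,|b_{\ka'}|$. Expand the square. Bound $A_{\ka_1}B_{\ka_1'}A_{\ka_2}B_{\ka_2'}$ by $A_{\ka_1}^2B_{\ka_1'}^2+A_{\ka_2}^2B_{\ka_2'}^2$ if $|\ka_1-\ka_2|\le10\te$, and by $A_{\ka_1}^2B_{\ka_2'}^2+A_{\ka_2}^2B_{\ka_1'}^2$ otherwise. Only separated pairs appear, each $O(1)$ times. The total is $O(\nu_*\te^{-2}m_{a,b}(\te)^2)$.

(c) Let $R'=\max\{R,1/(\la\te)\}$. The $\ell^2$-valued multiplier $(\varphi^\pm_\ka)_\ka$ is smooth at scale $1/R'$, so it is bounded on $L^2$ with polynomial weights at scale $R'$. With Bernstein's inequality across the sector we get
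\[
\frac1R\sum_\ka\int_{|x|\le R}|\varphi_\ka^\pm G|^2dx\ls\frac1{R'}\int(1+|x|/R')^{-10}|G|^2dx.
\]
This holds around every centre, which proves (c).
\end{proof}

\subsection{Bootstrap assumptions}\label{s24}

Fix $\eta\in C_0^\infty(\B_1)$ with $\sum_{j\in\Z^3}\eta(\cdot-j)=1$. For a local solution let $\bar u$ be its mean on $\B_4$, and put $v=\eta(u-\bar u)$. We say that $u$ has \emph{level $n$} if $\|\p^2u\|_{H^1(\B_4)}\le2^n\ve$. We prove the following by induction on $n$, with a large absolute constant $C_0$.

\medskip\noindent
{\bf(BA$_n$)} \emph{To each local solution of level $n$ one can assign positive numbers $c_\la$, $\la\le2^L$, with
\begin{equation}\label{env1}
\|c_\la\|_{\ell^2}\le C_0\ve,\qquad\|\la c_\la\|_{\ell^2}\le C_0D,
\end{equation}
in such a way that $\|f\|_X\le C_0$ and $N(f,g)\le C_0$ whenever each of $f,g$ is an atom or one of the waves $\la P_\la v/c_\la$.}
\medskip

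Here $f$ and $g$ may come from different solutions and different coefficients.

Assume (BA$_n$). Let $\cF$ consist of all atoms and all dilates $4f(4\,\cdot)$ of the waves $f=\la P_\la v/c_\la$. Then
\begin{equation}\label{family}
\|f\|_0+N(f,g)\ls C_0\qquad(f,g\in\cF),
\end{equation}
where the bound becomes $O(C_0^2)$ if one of the frequencies is $O(1)$. Indeed, at large frequencies $N$ is invariant under the dilation and atoms are dilates of bounded multiples of atoms. At frequencies $O(1)$ we use \eqref{triv}. Define
\[
\|\phi\|_Z=\|\phi\|_0+\sup_{f\in\cF}N(f,\phi),\quad\|\phi\|_Y=\|\phi\|_X+\|\phi\|_Z,\quad\|f\|_S=\|f\|_X+\sup_{\|\phi\|_Z\le1}N(f,\phi).
\]
The last supremum runs over waves of all frequencies. Solutions will be measured in $S$ and test functions in $Y$. By \eqref{family} and Lemma \ref{l:mod}(c),
\begin{equation}\label{SY}
N(f,\phi)\le\|f\|_S\|\phi\|_Z,\qquad\|f\|_Y\le C(C_0)\|f\|_S,\qquad\|f\|_S\ls\|f\|_{X^1}.
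\end{equation}

\section{Multilinear estimates}\label{s3}

In this section $\rho$ is fixed and all frequencies are $O(2^L)$, except that of the wave $h$ in Lemma \ref{l:clo}. A list of waves is \emph{normalized} if their $X$ norms are $O(1)$ and $N=O(1)$ for any two different entries.

\subsection{Products}

The part of $ab$ with nearly parallel directions is
\[
\pi_\te(a,b)=\sum_{\ka,\ka'\in\Sigma_\te,\ |\ka-\ka'|\le\te}a_\ka b_{\ka'}.
\]
Lemma \ref{l:bil}(b) applies to $\pi_\te-\pi_{\te/2}$ and to $a^cb^c-\pi_1(a,b)$. Put
\[
\gamma_\mu(\te)=\te^{1/2}+\min\{(\mu\te^3)^{1/2},L^{-1}(\mu\te^3)^{-1/2}\}.
\]
The second term has $\ell^1$ norm $O(L^{-1/2})$. Hence $\|\gamma_\mu\|_\varpi+\|\gamma_\mu\|_{\ell^1}\ls1$.

\begin{lemma}\label{l:prod}
Let $a$ be a $\mu$-wave and $b$ a $\la$-wave, $\mu\ls\la$. Suppose $\nu\approx\la$ or $\nu\ls\la\approx\mu$. Put $\nu_*=\mu\nu/\la$ and
\[
\beta_{a,b}(\te)=\sum_{\vt\ls\nu/\la}\min\Big\{\frac\te\vt,\frac\vt\te\Big\}\Big(m_{a,b}(\vt)+\gamma_\mu(\vt)\bar X_a(\mu\vt^2)\bar X_b(\mu\vt^2)\Big).
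\]
Then for $\te\ls\nu/\la$ and $d\approx\mu\la\te^2/\nu$,
\begin{align}
\|\tP_\nu(ab-\pi_\te(a,b))\|&\ls\nu_*^{1/2}\te^{-1}\beta_{a,b}(\te),\label{P1}\\
X_{\tP_\nu(ab)}(d)&\ls\mu\beta_{a,b}(\te).\label{P2}
\end{align}
Furthermore,
\begin{equation}\label{P0}
\|Q(a,b)\|+\|b\Box a\|\ls\min\big\{\la\mu^{3/2}\big(N(a,b)+\bar X_a(\mu)\bar X_b(\mu)\big),\ \la\mu^2\|a\|_0\|b\|\big\}.
\end{equation}
If $a,b$ are normalized, then $\|\beta_{a,b}\|_\varpi\ls1$ and
\begin{equation}\label{P3}
\|\tP_\nu(ab)\|_{X^1}\ls\mu\log(2+\la/\mu).
\end{equation}
\end{lemma}
\begin{proof}
Apply Lemma \ref{l:sec}(a) at modulation $\mu(\nu/\la)^2$, and Bernstein's inequality. This bounds $\tP_\nu(ab-a^cb^c)$ by the term $\vt\approx\nu/\la$ on the right of \eqref{P1}. Next write $a^cb^c-\pi_\te$ as a telescoping sum over $\vt\ge\te$. Angles $\vt\gg\nu/\la$ give no output at frequency $\nu$, because $\omega(\zeta)$ is even. So Lemma \ref{l:bil}(b) yields \eqref{P1}.

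Let $\sigma=\mu\la\te^2\approx\nu d$, and note that $d^{1/2}\nu_*^{1/2}\te^{-1}\approx\mu$. To prove \eqref{P2} we must split $\tP_\nu\pi_\te(a,b)=F'+F''$ with
\begin{equation}\label{goal}
\|F''\|+\sigma^{-1}\|\Box F'\|\ls\nu_*^{1/2}\te^{-1}\beta_{a,b}(\te).
\end{equation}
We may assume $\bar X_a(\mu\te^2)=\bar X_b(\mu\te^2)=1$. If $\mu\te^3\le L^{-1}$, take $F'=0$ and use Lemma \ref{l:bil}(a). Otherwise split $a$ and $b$ at modulation $\mu\te^2$ and take $F'=\tP_\nu\pi_\te(a',b')$. Then $\|F''\|\ls\nu_*^{1/2}\te^{-1/2}$ by Lemma \ref{l:bil}(a).

Expand $\Box(a'_\ka b'_{\ka'})$ by \eqref{null} and \eqref{Qform}. By Lemmas \ref{l:sec}(c) and \ref{l:bil}(a), the terms containing $\Box a'_\ka$, $\Box b'_{\ka'}$, $\dot a'_\ka$ or $\dot b'_{\ka'}$ contribute to $\|\Box F'\|$ at most
\[
C\la(\mu^{1/2}\te+L^{-1}\te^{-1})(\nu_*\mu\te)^{1/2}\approx\sigma\nu_*^{1/2}\te^{-1}\gamma_\mu(\te).
\]
The commutator $[\Box,\tP_\nu]$ contributes $O(L^{-1}\nu\mu\te^{1/2})$, which is no larger. The remaining term has the symbol $1-\omega\cdot\omega'=O(\te^2)$. Replacing $a',b'$ by $a,b$ in it costs $O(\sigma\nu_*^{1/2}\te^{-1/2})$. After that, telescoping over $\vt\le\te$ and Lemma \ref{l:bil}(b) bound it by $C\mu\la\nu_*^{1/2}\sum_{\vt\le\te}\vt\,m_{a,b}(\vt)$. This proves \eqref{goal}.

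The second bound in \eqref{P0} is Bernstein's inequality. For the first, split $a,b$ at modulation $\mu$. Bernstein's inequality handles the parts of $Q(a,b)$ that contain $a''$, $b''$, $a-a^c$ or $b-b^c$. The rest is bounded by the computation above, with $\te=1$ and all pairs $\ka,\ka'$. Also $\|\Box a\|_{L^2_tL^\infty_x}\ls\mu^{5/2}\bar X_a(\mu)$ by \eqref{comm0}.

Finally let $a,b$ be normalized. Young's inequality gives $\|\beta_{a,b}\|_\varpi\ls1$. So \eqref{P2} and \eqref{l1} bound the terms $d\ls\nu_*$ in \eqref{P3}. For $\mu\le d\le\la$, split $b$ at modulation $d$. Then $\|ab''\|\ls\mu d^{-1/2}$, and $\|\Box(ab')\|\ls\mu\la d^{1/2}$ by \eqref{P0}. Each such $d$ contributes $O(\mu)$.
\end{proof}

The next lemma shows that bounds for $N$ pass to products.

\begin{lemma}\label{l:clo}
Let $b$ be a $\la$-wave and let $h$ be any wave.

{\rm(a)} Let $a$ be a $\mu$-wave, $\mu\ls\la$, with $a,b$ normalized. Then $f=\tP_\la\pi_\te(a,b)$ satisfies
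\[
\|f\|_0\ls\mu\te^{1/2},\qquad N(h,f)\ls\mu\te^{1/4}\big(N(h,b)+\|h\|_0\big).
\]

{\rm(b)} Let $g=g_0+\sum_{\mu\ll\la}g_\mu$, where $g_0$ is a constant, $g_\mu$ is a $\mu$-wave, and all partial sums $g_{\le\mu}$ are $O(1)$ in $L^\infty$. Suppose $\|b\|_X\ls1$ and $\sum_\mu\mu^2(\|g_\mu\|_X+N(g_\mu,b))^2\ls1$. Then
\[
\|gb\|_X\ls1,\qquad N(h,gb)\ls N(h,b)+\|h\|_0.
\]
\end{lemma}
\begin{proof}
Fix an angle $\vt$. For $\ka_1\in\Sigma_\vt$ let $b^\flat$ be the sum of the $b_{\ka_2}$ with $\ka_2\in\Sigma_{\vt/2}$ and $|\ka_2-\ka_1|\le\vt/40$. Refining $h$ in the same way, we find
\begin{equation}\label{flat}
\vt^2\sum_{\ka_0,\ka_1\text{ separated}}[h_{\ka_0},b^\flat]^2\ls m_{h,b}(\vt/2)^2.
\end{equation}

(a) The first bound follows from $\sum_\ka|a_\ka|^2\ls\mu^2\te$. Suppose next that $\te\le c\vt\la/\mu$ with $c$ small. Let $\zeta=\zeta_a+\zeta_b$ contribute to $P_{\ka_1}f$. Then $\xi=-(\tau+O(\te_0\la))\omega(\zeta_b)+O(\mu\te)$ and $|\tau|\approx\la$. Hence $|\omega(\zeta)-\omega(\zeta_b)|\le\vt/100$, and $b^c$ may be replaced by $b^\flat$ in $P_{\ka_1}f$. The Cauchy--Schwarz inequality in $\ka$, Lemma \ref{l:bil}(c) and \eqref{flat} give
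\begin{equation}\label{c1}
m_{h,\tP_\la\pi_\te(a,b)}(\vt)\ls\mu\te^{1/2}m^*_{h,b}(\vt/2)\qquad\text{if }\te\le c\vt\la/\mu.
\end{equation}
By \eqref{triv} and \eqref{P1},
\begin{equation}\label{c2}
m_{h,\tP_\la(ab-\pi_\te(a,b))}(\vt)\ls\mu(\vt\mu/\la)^{1/2}\|h\|_0\qquad\text{if }\te\gs\vt\la/\mu.
\end{equation}
If $\te>c\vt\la/\mu$, choose $\te'\approx c\vt\la/\mu$ for which \eqref{c1} holds, and bound $\pi_\te-\pi_{\te'}$ by using \eqref{c2} twice. This case occurs only for $\vt\ls\te$. Taking the norm $\|\cdot\|_\varpi$ in $\vt$ proves (a).

(b) Multiplication by $g_{\le c\la\vt}$ changes directions by at most $\vt/100$. So
\[
P_{\ka_1}(g_{\le c\la\vt}\,b)=P_{\ka_1}\big(g_{\le c\la\vt}(b^\flat+b-b^c)\big).
\]
By \eqref{flat}, \eqref{triv} and Lemma \ref{l:sec}(a), this contributes $O(m^*_{h,b}(\vt/2)+\vt^{3/2}\|h\|_0)$ to $m_{h,gb}(\vt)$. For $\mu>c\la\vt$ apply \eqref{c1} and \eqref{c2} with $a=\mu g_\mu$ and $\te\approx\vt\la/\mu$. Both sums over $\mu$ are geometric. Hence $m_{h,gb}(\vt)\ls m^*_{h,b}(\vt/2)+\vt^{1/2}\|h\|_0$.

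To bound $X_{gb}(d)$, split $b$ at modulation $d$. Then $\|g_{\le d}b''\|\ls d^{-1/2}$, and by \eqref{P0},
\[
\|\Box(g_{\le d}b')\|\ls\la d^{1/2}+\sum_{\mu\le d}\la(\mu^{1/2}+\mu d^{-1/2})\ls\la d^{1/2}.
\]
By \eqref{P2} and the Cauchy--Schwarz inequality, $\sum_{\mu>d}X_{g_\mu b}(d)\ls(\sum_{d<\mu\ll\la}\varpi(\sqrt{d/\mu})^2)^{1/2}\ls1$.
\end{proof}

\subsection{Null form estimates}

By \eqref{null},
\begin{equation}\label{tri}
2\int Q(a,b)f=\w{\Box f,ab}-\w{\Box b,af}-\w{\Box a,bf}.
\end{equation}

\begin{lemma}\label{l:tri}
Let $a,b,f$ be normalized. Suppose their frequencies, in some order, are $\mu,\la,\la'$ with $\mu\ls\la\approx\la'$. Then $|\int Q(a,b)f|\ls\mu\la\log(2+\la/\mu)$.
\end{lemma}
\begin{proof}
In each term of \eqref{tri}, project the product to the frequency of the third factor. By \eqref{comm0} the error is $O(\mu\la)$. Then use Lemma \ref{l:mod}(d) and \eqref{P3}.
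\end{proof}

This bound cannot be summed over low frequencies against $\ell^2$ coefficients. The next one can.

\begin{lemma}\label{l:key}
Let $b,\phi$ be $\la$-waves. For $\mu,\nu\ls\la$ let $a^\mu$ be a $\mu$-wave and $h^\nu$ a $\nu$-wave, such that each list $a^\mu,h^\nu,b,\phi$ is normalized. Put $f^\nu=\tP_\la(h^\nu\phi)$. Then for nonnegative sequences $c,c'$,
\[
\sum_{\mu\ls\nu\ls\la}\frac{c_\mu c'_\nu}{\mu\nu}\Big(\Big|\int Q(a^\mu,b)f^\nu\Big|+\Big|\int\Box a^\mu\,bf^\nu\Big|\Big)
+\sum_{\mu\ls\nu\ll\la}\frac{c_\mu c'_\nu}{\mu\nu}\Big|\int Q(a^\mu,h^\nu)b\phi\Big|\ls\la\|c\|_{\ell^2}\|c'\|_{\ell^2}.
\]
\end{lemma}
\begin{proof}
The second sum reduces to the first, because $\int Q(a,h)b\phi=-\int(\Box a\,bh\phi+Q(a,b)h\phi+Q(a,\phi)hb)$. Write $a=a^\mu$. Let $I_1(f)=\w{\Box f,ab}-\w{\Box b,af}$ and $I_2(f)=\w{\Box a,bf}$. We claim that for every $\la$-wave $f$,
\begin{equation}\label{claim}
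|I_1(f)|+|I_2(f)|\ls\mu\la\Big(\|f\|_0+N(a,f)+N(b,f)+\sum_{1\le d\le\mu}\alpha_\mu(d)X_f(d)\Big),
\end{equation}
where $\alpha_\mu(d)=(\beta_{a,b}+\gamma_\mu)(\sqrt{d/\mu})+\gamma_\la(\sqrt{d/\la})$.

For $I_2$, argue as in Lemma \ref{l:tri} and apply \eqref{P2} to $\tP_\mu(bf)$. The terms $m_{b,f}$ sum to $O(N(b,f))$ by \eqref{l1}. The other terms involve $X_f$ only at $\la\vt^2\ls\mu$, with weight $\gamma_\la(\vt)$.

For $I_1$, split $b$ and $f$ at modulation $\mu$. Then
\[
I_1=\w{\Box f',ab}-\w{\Box b',af}+\w{f'',\Box(ab')}-\w{b'',\Box(af')}+\w{f'',[\Box,a]b''}.
\]
By \eqref{P0} the last three terms are $O(\mu\la(\bar X_f(\mu)+N(a,f)))$. By \eqref{comm0}, Lemma \ref{l:mod}(d) and \eqref{P2}, the first two are at most
\[
C\mu\la\Big(\|f\|+\sum_{1\le d\le\mu}\big(\beta_{a,b}(\sqrt{d/\mu})X_f(d)+\beta_{a,f}(\sqrt{d/\mu})\big)\Big).
\]
The sum of $\beta_{a,f}$ is treated as for $I_2$. This proves \eqref{claim}.

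Now let $\te=\sqrt{\mu/\nu}$ and write $f^\nu=f_1+f_2$ with $f_1=\tP_\la\pi_\te(h^\nu,\phi)$. Put $\alpha'_\nu(d)=\beta_{h^\nu,\phi}(\sqrt{d/\nu})+(d/\nu)^{1/8}$. By \eqref{P1}, \eqref{P2} and Lemma \ref{l:clo}(a),
\begin{gather*}
\mu^{1/2}\|f_2\|+\|f_1\|_0+N(a,f_1)+N(b,f_1)\ls\nu\alpha'_\nu(\mu),\\
X_{f_1}(d)\ls\nu\alpha'_\nu(d)+\nu(d/\mu)^{1/2}\alpha'_\nu(\mu).
\end{gather*}
Use \eqref{P0} for $f_2$ and \eqref{claim} for $f_1$. Since $\alpha_\mu(\mu)\approx1$,
\[
|I_1(f^\nu)|+|I_2(f^\nu)|\ls\mu\nu\la\sum_{1\le d\le\mu}\alpha_\mu(d)\alpha'_\nu(d).
\]
The sequence $\alpha_\mu(d)$ is $(d/\mu)^{1/20}+L^{-1/2}$ times a sequence bounded in $\ell^2_d$. There are $O(L)$ values of $\mu$, so
\[
\Big\|\sum_{\mu\ge d}c_\mu\alpha_\mu(d)\Big\|_{\ell^2_d}\ls\|c\|_{\ell^2}+L^{-1/2}\|c\|_{\ell^1}\ls\|c\|_{\ell^2}.
\]
The same holds for $c'$ and $\alpha'$. The Cauchy--Schwarz inequality in $d$ ends the proof.
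\end{proof}

\section{Energy estimates for pairs of waves}\label{s4}

Assume (BA$_n$), and let $\ve$ be so small that atoms have $Y$ norm at most $\ve^{-1/2}$. Call a $\mu$-wave $a$ \emph{almost free} if it is an atom, or if
\begin{equation}\label{free}
\|a\|\le1,\qquad\|a\|_Y\le\ve^{-1/2},\qquad|\w{\Box a,\phi}|\le\mu\big(\|\phi\|+\ve^{1/2}\|\phi\|_Y\big)\ \text{ for all $\mu$-waves }\phi.
\end{equation}
The point of the next lemma is that its constants do not depend on $C_0$.

\begin{lemma}\label{l:lin}
If $a$ and $b$ are almost free, possibly for different coefficients, then $\|a\|_X\ls1$ and $N(a,b)\ls1$.
\end{lemma}
\begin{proof}
Let $\mu,\la$ be the frequencies of $a,b$, in either order. Put $A=\mu^{-1}\p_ta$ and $B=\la^{-1}\p_tb$.

\emph{Step 1. The $X$ norm.} We may assume \eqref{free} and $\mu\gg1$. For $d\ge1$, the function $\tP_\mu\Box^{-1}\Pi_{\mu d}a$ is $O(\mu^{-1}d^{-1/2}\|\Pi_{\mu d}a\|)$ times an atom. Testing \eqref{free} with it and using \eqref{comm0} gives $\|\Pi_{\mu d}a\|\ls d^{-1/2}$. Hence $X_a(d)\ls1$.

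Next let $q(t)$ increase from $0$ to $1$ and have frequency $\ll\mu$. The proof of Lemma \ref{l:clo}(b) gives $\|qA\|_Y\ls\|a\|_Y$. Indeed, $q$ does not change directions, and $d\|q-q_{\le d}\|_{L^2_t}+\|\p_tq_{\le d}\|_{L^2_t}\ls d^{1/2}$. Testing with $qA$ gives $\int\p_tq\,|\p a|^2\ls\mu^2$. Since $q$ may be translated, Bernstein's inequality in time gives $\|a\|_{L^\infty_tL^2_x}\ls1$.

\emph{Step 2. A div-curl identity.} Let $\ka,\ka'\in\Sigma_\te$ be separated. In this proof $\vt$ denotes $|\ka-\ka'|$. Choose a unit vector $e$ with
\[
e\cdot\ka\approx\vt,\qquad-e\cdot\ka'\approx\vt,\qquad|e\cdot\ka|,|e\cdot\ka'|\le0.99.
\]
One can take $(\ka-\ka')/\vt$, rotated by $\pi/4$ if $\vt>\sqrt3$. Let $y=x\cdot e$. Let $\int_\perp$ and $\|\cdot\|_\perp$ be the integral and the $L^2$ norm on the lines where $t$ and $y$ are constant. Put
\[
\cI_{\ka\ka'}(s)=\sup_{y_0}\iint\|A_\ka\|_\perp^2(t,y)\,\|B_{\ka'}\|_\perp^2(t-s,y-y_0)\,dydt,\qquad
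\cJ=\sup_s\sum_\te\frac{\te^2}{\varpi(\te)^2}\sum_{\ka,\ka'}\cI_{\ka\ka'}(s).
\]
Here and below the sums run over separated pairs. Bernstein's inequality shows, as in \eqref{triv}, that $\cJ<\infty$. Every disc of radius $R$ lies in a strip of width $2R$, so $N(a,b)^2\ls N(A,B)^2\ls\cJ$.

The densities
\[
\mathsf e=\mu^{-2}\!\int_\perp(\rho|\p_ta_\ka|^2+|\nabla a_\ka|^2),\qquad\mathsf p=-2\mu^{-1}\!\int_\perp A_\ka\,\p_ya_\ka,\qquad\mathsf s=2\mu^{-1}\!\int_\perp A_\ka\Box a_\ka
\]
satisfy $\p_t\mathsf e+\p_y\mathsf p=\mathsf s$. Define $\mathsf e',\mathsf p',\mathsf s'$ from $b_{\ka'}$ and translate them by $(s,y_0)$. The shift $s$ is common to all pairs, while $y_0$ nearly attains the supremum for the given pair. Differentiating $\iint_{y<y'}\mathsf e(y)\mathsf e'(y')$ in time gives
\begin{equation}\label{dc}
\iint(\mathsf p\mathsf e'-\mathsf e\mathsf p')\,dydt=\iint\Big(\mathsf s\,q_{\ka\ka'}+\mathsf s'\int_{-\infty}^y\mathsf e\Big)dydt,\qquad q_{\ka\ka'}:=\int_y^\infty\mathsf e'.
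\end{equation}

We have $-\mu^{-1}\p_ya_\ka=(e\cdot\ka)A_\ka+k*A_\ka$, where $k$ has the symbol
\[
(|\xi|/|\tau|-1)\,e\cdot\omega+e\cdot(\omega-\ka).
\]
Localize the first factor to boxes of size $\mu\times\te_0\mu\times\te_0\mu$, and the others to the sector. This gives $\|k\|_{L^1}\le C\te_0\vt$ with $C$ independent of $\te_0$, and the decay of $k$ in time is uniform in the pair. The same holds for $b_{\ka'}$. Also $\mathsf e$ lies between $\frac12\|A_\ka\|_\perp^2$ and $C$ times an average of translates of $\|A_\ka\|^2_\perp$, and similarly for $\mathsf e'$. So the left side of \eqref{dc} is at least $c\vt\cI_{\ka\ka'}(s)-C\te_0\vt\cI^*_{\ka\ka'}(s)$, with $c,C$ independent of $\te_0$.

Multiply by $\te^2/(\vt\varpi^2)$ and sum. For small $\te_0$ the starred terms are absorbed, and
\begin{equation}\label{J}
\cJ\ls\sup_s\sum_\te\frac\te{\varpi(\te)^2}\Big|\mu^{-1}\sum_\ka\w{\Box a_\ka,q_\ka A_\ka}\Big|+(a\leftrightarrow b),\qquad q_\ka:=\sum_{\ka'}\frac\te\vt\,q_{\ka\ka'}.
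\end{equation}
By symmetry it is enough to treat the first term. Let $\bar q_{\ka'}(t)=\int\mathsf e'dy$. By Step 1 and Young's inequality, for each $t$,
\begin{equation}\label{qb}
\sum_{\ka'}\bar q_{\ka'}\ls1,\qquad\sum_\ka\|q_\ka\|^2_{L^\infty_x}\ls1.
\end{equation}

\emph{Step 3. The commutator.} Write $\Box a_\ka=P_\ka\Box a+[\Box,P_\ka]a$ and use \eqref{factor}. The commutator with $\chi^\pm$ contributes $O(\sum_\te\te\varpi^{-2})=O(1)$ to \eqref{J}. For the commutator with $\varphi^\pm_\ka$, apply \eqref{comm} to $g=\mu^{-2}\p_t^2\chi^\pm a$. Since $\varpi^{-2}\le L$, its contribution is at most
\[
C\int\sum_\te\sum_{\ka,\ka'}\frac\te\vt\Big(\|A_\ka\|^2_{L^2_x}+\|\tilde\varphi_\ka^\pm g\|_{L^2_x}^2+L^2\|\varphi^\pm_\ka(r_\ell g)\|^2_{L^2_x}\Big)\bar q_{\ka'}\,dt,\qquad\ell\approx\mu\te.
\]
For the first two terms use Plancherel's theorem in both factors. A fixed pair of directions $\omega,\omega'$ occurs with total weight $\sum_{\te\ls|\omega-\omega'|}\te/|\omega-\omega'|\ls1$. By \eqref{qb} and \eqref{adm}, the third term is $O(L^2\sum_\ell\|r_\ell g\|^2)=O(\|g\|^2)$. The total is $O(1)$.

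The remaining part of the inner sum in \eqref{J} is $\mu^{-1}\w{\Box a,\phi}$, where $\phi=\sum_\ka P_\ka(q_\ka A_\ka)$. By orthogonality $\|\phi\|\ls\|a\|$ and $\|\phi\|_0\ls1$. If $a$ is an atom, this part is therefore $O(1)$. Otherwise we claim that
\begin{equation}\label{phiY}
\|\phi\|_Y\ls\te^{-1/2}\big(1+\|a\|_Y+\cJ^{1/2}\big).
\end{equation}
Since $\sum_\te\te^{1/2}\varpi^{-2}\ls1$, the bounds \eqref{free}, \eqref{J} and \eqref{phiY} give $\cJ\ls1+\cJ^{1/2}$. This proves the lemma. It remains to show \eqref{phiY}.

\emph{Step 4. The $Z$ norm of $\phi$.} Let $h$ be a wave and $\te'$ an angle. Split $q_\ka=q^{lo}_\ka+q_\ka^{hi}$ at spatial frequency $c\mu\te'$. For $\ka_1\in\Sigma_{\te'}$, we may replace $A^c$ by $A^\flat$ in $P_{\ka_1}P_\ka(q_\ka^{lo}A_\ka)$, as in Lemma \ref{l:clo}. Use the Cauchy--Schwarz inequality in $\ka$, \eqref{qb} and \eqref{flat}. There are $O(1/\te)$ sectors $\ka$, so the low part contributes $O(\te^{-1/2}m^*_{h,A}(\te'/2))$ to $m_{h,\phi}(\te')$.

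The spatial frequencies of $q_{\ka\ka'}$ are parallel to $e$, which is transversal to $\ka$. Hence $P_\ka(q_\ka^{hi}A_\ka)=0$ unless $\te'\ls\te$. Moreover, $|q^{hi}_\ka|\ls1$, and $|q_\ka^{hi}|$ is bounded by $C(\mu\te')^{-1}$ times a spatial average of $\sum_{\ka'}\mathsf e'$. Therefore
\[
\sum_\ka\|q^{hi}_\ka A_\ka\|^2\ls(\mu\te')^{-1}\te^{-2}\cJ.
\]
By \eqref{triv}, the high part contributes $O((\te'/\te)\cJ^{1/2}\|h\|_0)$, and only for $\te'\ls\te$. Thus
\[
N(h,\phi)\ls\te^{-1/2}\big(N(h,a)+\cJ^{1/2}\|h\|_0\big).
\]
For $h\in\cF$ we have $\|h\|_0\ls C_0$. So the term $\cJ^{1/2}$ in \eqref{phiY} carries a factor $C_0$. This does no harm in Step 3, where $\|\phi\|_Y$ is multiplied by $\ve^{1/2}\le C_0^{-1}$.

\emph{Step 5. The $X$ norm of $\phi$.} For $d\le1/\te$ use $X_\phi(d)\le d^{1/2}\|\phi\|$. For $d>1/\te$, split $a$ and $b$ at modulation $d$. Define $\tilde q_{\ka\ka'}$ by replacing $b$ with $b'$ in $q_{\ka\ka'}$ and then mollifying in $y$ at scale $\vt/d$. We have $\p_tq_{\ka\ka'}=\mathsf p'+\int_y^\infty\mathsf s'$, and $|\mathsf p'|$ is at most $C\vt$ times a spatial average of $\mathsf e'$. Applying these facts to $b'$ gives
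\begin{equation}\label{W}
|q_{\ka\ka'}-\tilde q_{\ka\ka'}|+d^{-1}|\p_t\tilde q_{\ka\ka'}|+d^{-1}\vt|\p_y\tilde q_{\ka\ka'}|\ls W_{\ka\ka'}+\sigma_{\ka'}(t).
\end{equation}
Here $W_{\ka\ka'}$ is $\vt/d$ times a spatial average of $\mathsf e'$, and $W_{\ka\ka'}\ls\bar q_{\ka'}$. The error, evaluated at time $t-s$, is
\[
\sigma_{\ka'}=\la^{-2}\big(\|\p b''_{\ka'}\|_{L^2_x}+d^{-1}\|\Box b'_{\ka'}\|_{L^2_x}\big)\big(\|\p b_{\ka'}\|_{L^2_x}+\|\p b'_{\ka'}\|_{L^2_x}\big).
\]
By Step 1 and Lemmas \ref{l:mod}(a) and \ref{l:sec}(b), $\|\sum_{\ka'}\sigma_{\ka'}\|_{L^2_t}\ls d^{-1/2}+(\te d)^{-1}\ls(\te d)^{-1/2}$. By the Cauchy--Schwarz inequality in $\ka'$ and \eqref{qb},
\begin{equation}\label{W2}
\sum_\ka\int\Big(\sum_{\ka'}\frac\te\vt\|W_{\ka\ka'}A_\ka\|_{L^2_x}\Big)^2dt\ls\frac\te d\sum_{\ka,\ka'}\cI^*_{\ka\ka'}\ls\frac\cJ{\te d}.
\end{equation}
The same bound holds with $\mu^{-1}\p_tA_\ka$ or $(\mu\vt)^{-1}\p_yA_\ka$ in place of $A_\ka$. Replacing $A$ by $A'=\mu^{-1}\p_ta'$ adds $O(1/d)$.

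Put $\phi'=\sum_{\ka,\ka'}\frac\te\vt P_\ka(\tilde q_{\ka\ka'}A'_\ka)$. By \eqref{W} and \eqref{W2}, $\|\phi-\phi'\|\ls(\te d)^{-1/2}(1+\cJ^{1/2})$. To compute $\Box\phi'$, commute $\Box$ with $P_\ka$. By the dual of Lemma \ref{l:sec}(b) this costs $O(\mu/\te)$. Then use, for $q=q(t,y)$,
\[
\Box(qF)=q\Box F+\p_t(\rho q_tF)+\rho q_tF_t-\p_y(q_yF)-q_yF_y.
\]
The operators $P_\ka\p_t$ and $P_\ka\p_y$ have norms $O(\mu)$ and $O(\mu\vt)$. So \eqref{W}, \eqref{W2} and Lemma \ref{l:sec}(b) give
\[
\|\Box\phi'\|\ls\mu\te^{-1}+\mu d^{1/2}+\mu d(\te d)^{-1/2}(1+\cJ^{1/2}).
\]
Hence $X_\phi(d)\ls\te^{-1/2}(1+\cJ^{1/2})$, which completes the proof.
\end{proof}

\section{Improved estimates and proof of Theorem \ref{thm1}}\label{s5}

\subsection{Paralinearization}\label{s51}

Assume (BA$_n$). In Sections \ref{s51}--\ref{s53}, implied constants may depend on $C_0$. An \emph{envelope} is a sequence $c_\la$, $\la\ls2^L$, with $\|c_\la\|_{\ell^2}\ls\ve$, $\|\la c_\la\|_{\ell^2}\ls D$ and
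\begin{equation}\label{env2}
(\la/\mu)^2c_\la\le c_\mu\le(\mu/\la)^{1/4}c_\la\quad(\mu\ge\la),\qquad c_\la\ge L^{-1/2}\min\{\ve,D/\la\}.
\end{equation}
By Young's inequality, every sequence with the two $\ell^2$ bounds lies below an envelope. Fix an envelope. Let $\cA$ be the class of sums $a=a_0+\sum_{\mu\le2^{L+2}}a_\mu$, where $a_0$ is constant, all partial sums are $O(1)$, and $a_\mu$ is a $\mu$-wave with $\mu\|a_\mu\|_S\ls c_\mu$.

Fix $\la$, and for $a,h\in\cA$ write
\[
a_<=a_0+\sum_{\mu\ll\la}a_\mu,\qquad\tilde a=\sum_{\mu\approx\la}a_\mu,\qquad T_ha=\sum_{\mu\ll\la}h_{\ll\mu}a_\mu.
\]
By Lemma \ref{l:clo}(b) and \eqref{SY}, multiplication by $a_<$ is bounded on $\la$-waves in $S$ and in $Y$. So is multiplication by the low frequency part of a smooth cutoff. By \eqref{SY}, a list of waves is normalized if one is bounded in $Y$ and the others are bounded in $S$.

Since $\rho$ is not constant, mismatched frequencies interact. If the spectra of $\p a\,\p b$ and $F$ are at distance $\gs\ell$, we can replace $Q(a,b)$ by $(\rho-\rho_{c\ell})\p_ta\,\p_tb$ in $\int Q(a,b)F$. Thus
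\begin{equation}\label{mis}
\Big|\int Q(a,b)F\Big|\ls(L\ell)^{-1}\|\p_ta\,\p_tb\,F\|_{L^1}.
\end{equation}

\begin{lemma}\label{l:R}
Let $a,b\in\cA$.

{\rm(a)} If $F$ is a $\la$-wave with $\|F\|_Y\le1$, then
\[
\int Q(a,b)F=\int\big(Q(a_<,\tilde b)+Q(b_<,\tilde a)\big)F+O(\ve c_\la).
\]

{\rm(b)} Let $h$ be a $\nu$-wave and $\phi$ a $\la$-wave, $\nu\ls\la$. Suppose one has norm at most one in $S$ and the other in $Y$. Then for $j=0,1$,
\[
\Big|\int\p_t^jQ(a,b)\,h\phi\Big|\ls\la^j\nu\ve\big(c_\la\log^3(2+\la/\nu)+\ve\mathbf 1_{\nu\approx\la}\big).
\]
\end{lemma}
\begin{proof}
First let $F=\sum_{\nu'\ls\la}F_{\nu'}$, with $\nu'$-waves $F_{\nu'}$ bounded in $Y$. Then $\|F\|_{L^\infty}\ls\la$. By Lemma \ref{l:tri}, the terms $Q(a_\mu,b_{\mu'})$ with $\mu\approx\mu'\gs\la$ contribute $O(\sum_{\mu\gs\la}(\la/\mu)^{1/2}c_\mu^2)=O(\ve c_\la)$. For $\mu\gs\la$, pair $Q(a_{\ll\mu},b_\mu)$ with the part of $F$ whose frequency is not comparable to $\mu$. By \eqref{mis} the result is $O(\ve c_\mu\la/\mu)$. Hence
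\begin{equation}\label{red}
\int Q(a,b)F=\int Q(a_<,b_<)F+\int\big(Q(a_<,\tilde b)+Q(b_<,\tilde a)\big)\tP_\la F+O(\ve c_\la).
\end{equation}
If $F$ is a $\la$-wave, then by \eqref{mis} and \eqref{env2} the first term on the right is at most
\[
C(L\la)^{-1}\ve\sum_{\mu\le\la}\mu c_\mu\ls\ve c_\la.
\]
This proves (a).

For (b), apply \eqref{red} to $\p_t^j(h\phi)$, whose pieces are bounded by \eqref{P3} and \eqref{SY}. In the second term, use Lemma \ref{l:key} for the low frequencies $\mu\le\nu$, and Lemma \ref{l:tri} for $\nu<\mu\ll\la$. If $\nu\ll\la$, the first term is bounded as in (a). If $\nu\approx\la$, move $\p_t^j$ back to $a_<,b_<$ and use the second sum in Lemma \ref{l:key}.
\end{proof}

\begin{lemma}\label{l:PL}
Let $a,h\in\cA$.

{\rm(a)} Let $b,\phi$ be $\la$-waves, one with norm at most one in $S$ and the other in $Y$. Then
\[
\int hQ(a,b)\phi=\int Q(T_ha,b)\phi+O(\la\ve).
\]

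{\rm(b)} If $b\in\cA$ and $\phi$ is a $\la$-wave with $\|\phi\|_Y\le1$, then
\[
\int P_\la\big(hQ(a,b)\big)\phi=\int\big(Q(T_ha,P_\la\tilde b)+Q(T_hb,P_\la\tilde a)\big)\phi+O(\ve c_\la).
\]
\end{lemma}
\begin{proof}
(a) Measure the pieces $P_\nu(h\phi)$ in the same norm as $\phi$. By \eqref{P3} and Lemma \ref{l:clo}(b) they are $O(\min\{1,(\la/\nu)^{1/2}\})$. Also $\|h\phi\|_{L^\infty}\ls\la$. So by Lemma \ref{l:tri} and \eqref{mis}, the $a_\mu$ with $\mu\gs\la$ contribute $O(\la\ve)$. For $a_<$, \eqref{mis} lets us replace $h\phi$ by $\tP_\la(h\phi)$ with the same error. Lemma \ref{l:key} then bounds the terms with $h_\nu$ and $a_\mu$, $\nu\gs\mu$. The remaining terms are
\[
h_{\ll\mu}Q(a_\mu,b)=Q(h_{\ll\mu}a_\mu,b)-a_\mu Q(h_{\ll\mu},b),
\]
and Lemma \ref{l:key} applies to the last one as well.

(b) Move $P_\la$ to $\phi$. By Lemma \ref{l:R}(b), the $h_\nu$ with $\nu\gs\la$ contribute $O(\ve^2\sum_\nu(\la/\nu)^{1/2}c_\nu)=O(\ve c_\la)$. To $h_<P_\la\phi$ apply Lemma \ref{l:R}(a), and then part (a). We obtain $\int(Q(T_ha,\tilde b)+Q(T_hb,\tilde a))P_\la\phi+O(\ve c_\la)$.

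It remains to commute $P_\la$ with $g=h_{\ll\mu}a_\mu$. Let $k$ be the kernel of $P_\la$, and denote translation by a superscript. Then
\[
P_\la Q(g,\tilde b)-Q(g,P_\la\tilde b)=\int k(z)\big(Q(g^z-g,\tilde b^z)+(\rho^z-\rho)\p_tg^z\p_t\tilde b^z\big)dz.
\]
By Lemma \ref{l:mod}(b), $\|g^z-g\|_S\ls|z|(1+\mu|z|)c_\mu$. By Lemma \ref{l:tri} and Bernstein's inequality, the pairing with $\phi$ is $O((\mu/\la)^{1/2}c_\mu c_\la)$. Now sum over $\mu$.
\end{proof}

\subsection{Improvement of the bootstrap assumptions}

\begin{lemma}\label{l:BA}
If $C_0$ is a large absolute constant, $\ve$ is small and $L\ge L_0(\ve)$, then {\rm(BA$_n$)} holds for all $n\ge0$.
\end{lemma}
\begin{proof}
In this proof $C$ denotes absolute constants that do not depend on $C_0$. At level $0$ we have $D\le C\ve$, $|\p u|\le C\ve$ and $\|\Box v\|_{H^1}\le CD$. Put
\[
c_\la=\la\|P_\la v\|+\|\Box P_\la v\|+D/(L\la).
\]
Since $\|[\Box,P_\la]v\|\le CD/(L\la)$, \eqref{env1} holds. Each $\la P_\la v/c_\la$ is an atom. For two atoms the proof of Lemma \ref{l:lin} ends at Step 3 and does not use the bootstrap assumption. So (BA$_0$) holds.

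Now assume (BA$_n$), and let $u$ have level $n+1$.

\emph{Step 1. Localization.} For $z_j\in\frac14\Z^3\cap\B_3$, the function $u_j=u(z_j+\cdot/4)$ is a local solution of level $n$. Put
\[
w^\infty=\bar u+(u-\bar u)\sum_j\eta(4(\cdot-z_j))=\bar u+\sum_j\big(v_j+(\bar u_j-\bar u)\eta\big)(4(\cdot-z_j)).
\]
This function is bounded and equals $u$ on $\B_{5/2}$. Let $w_\la=P_\la(w^\infty-\bar u)$ and $w=\bar u+\sum_{\la\le2^{L+2}}w_\la$. By (BA$_n$), the definition of $\cF$ and Poincar\'e's inequality, the components of $w$ belong to $\cA$ for some envelope $c_\la$. Moreover,
\begin{equation}\label{trunc}
\|w-w^\infty\|_{H^s}\le C2^{L/10-(3-s)L}\quad(0\le s\le3),\qquad\|w-w^\infty\|_{L^\infty}\le C2^{-7L/5}.
\end{equation}
For $\la\le2^L$ put
\[
c^0_\la=\la\|\tP_\la(w^\infty-\bar u)\|+(\la^{-2}+L^{-1/2})\min\{\ve,D/\la\}.
\]
By Plancherel's theorem and Poincar\'e's inequality, $c^0$ satisfies \eqref{env1} with $C$ in place of $C_0$.

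Fix $\la\le2^L$ and let $\eta_<=P_{\ll\la}\eta$. Write $F\equiv0$ if, for all $\la$-waves $\phi$,
\[
|\w{F,\eta_<\phi}|\le Cc^0_\la\|\phi\|+O(\ve c_\la\|\phi\|_Y).
\]
With summation over repeated indices, we have
\begin{equation}\label{res}
\begin{gathered}
\Box w_\la+P_\la(wQ(w,w))\equiv0,\qquad P_\la(w^jQ(w^j,w))\equiv0,\\
w^jQ(w^j,w_\la)\equiv0,\qquad(w^i\Box w^j-w^j\Box w^i)w_\la\equiv0.
\end{gathered}
\end{equation}
To see this, first put $w^\infty$ in place of $w$. On $\B_{5/2}$ it satisfies \eqref{eq}, $u\cdot\p u=0$ and $u^i\Box u^j-u^j\Box u^i=0$. Outside $\B_2$, both $\eta_<\phi$ and $P_\la(\eta_<\phi)$ have $H^3$ norm at most $C\la^{-20}\|\phi\|$. So the pairings are at most $C\la^{-10}\|\p w^\infty\|\|\phi\|$; for the last one we use its divergence form. In addition, $\|[\Box,P_\la]w^\infty\|\le CL^{-1}\min\{\ve,D/\la\}$. Now pass to $w$. By \eqref{trunc} and the Sobolev inequality, the first two expressions change by $O(2^{-13L/10}D)$ in $L^2$, and the last two by $O(2^{-L/4}c_\la)$. These errors are acceptable for large $L$.

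\emph{Step 2. The equation for $w_\la$.} Define the antisymmetric matrix
\[
\Gamma^{ij}=T_{w^i}w^j-T_{w^j}w^i=\sum_{\mu\ll\la}\Gamma^{ij}_\mu,\qquad\Gamma^{ij}_\mu=w^i_{\ll\mu}w^j_\mu-w^j_{\ll\mu}w^i_\mu.
\]
Then $\mu\|\Gamma_\mu\|_S\ls c_\mu$. By Lemma \ref{l:PL}, the first three relations in \eqref{res} become
\[
\Box w^i_\la\equiv-2Q(T_{w^i}w^j,w^j_\la),\quad Q(T_{w^j}w^j,w^i_\la)+Q(T_{w^j}w^i,w^j_\la)\equiv0,\quad Q(T_{w^j}w^j,w^i_\la)\equiv0.
\]
For $b,\phi$ as in Lemma \ref{l:PL}(a), that lemma also gives
\[
\int\Box\Gamma^{ij}\,b\phi=-\int\big(Q(\Gamma^{ij},b)\phi+Q(\Gamma^{ij},\phi)b\big)=\int(w^i\Box w^j-w^j\Box w^i)b\phi+O(\la\ve).
\]
With the last relation in \eqref{res}, we conclude that
\begin{equation}\label{para}
\Box w_\la+2Q(\Gamma,w_\la)\equiv0,\qquad(\Box\Gamma)w_\la\equiv0.
\end{equation}

\emph{Step 3. The gauge transformation.} Define $U=I+\sum_{\nu\ll\la}U_\nu$ recursively by $U_\nu=U_{\ll\nu}\Gamma_\nu$, where partial sums include $I$. By antisymmetry, $U_\nu U_{\ll\nu}^T+U_{\ll\nu}U_\nu^T=0$. So $U_{\le\nu}U_{\le\nu}^T-I$ is a sum of terms $U_\mu U_{\mu'}^T$ with $\mu\approx\mu'$. Induction on $\nu$ and Lemma \ref{l:clo}(b) give, for small $\ve$,
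\[
\nu\|U_\nu\|_S\ls c_\nu,\qquad U_{\le\nu}U_{\le\nu}^T=I+O(\ve^2),\qquad\text{and hence}\quad U_{\le\nu}^TU_{\le\nu}=I+O(\ve^2).
\]
Write $U^TU-I=\sum_\nu(U_\nu^TU_{\ll\nu}+U_{\ll\nu}^TU_\nu)+\sum_{\mu\approx\nu}U_\mu^TU_\nu$. The first sum has partial sums $O(\ve^2)$, so Lemma \ref{l:clo}(b) applies to $\ve^{-1}$ times it. Each term of the second sum is a composition of two multipliers of norm $O(c_\nu)$. Thus, for $\la$-waves $f$,
\begin{equation}\label{UU}
\|(I-U^TU)f\|_S\ls\ve\|f\|_S.
\end{equation}

The relation $\equiv$ is preserved under multiplication by $U$. So \eqref{para} gives
\[
\Box(Uw_\la)\equiv2\big(Q(U,w_\la)-UQ(\Gamma,w_\la)\big)+(\Box U-U\Box\Gamma)w_\la.
\]
Here
\begin{align*}
\p U-U\p\Gamma&=\sum_{\mu\ll\nu}\p U_\mu\,\Gamma_\nu-\sum_{\mu\ls\nu}U_\nu\p\Gamma_\mu,\\
\Box U-U\Box\Gamma&=\sum_{\mu\ll\nu}\big(\Box U_\mu\,\Gamma_\nu+2Q(U_\mu,\Gamma_\nu)\big)-\sum_{\mu\ls\nu}U_\nu\Box\Gamma_\mu.
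\end{align*}
Each resulting term has one of the three forms in Lemma \ref{l:key}. Therefore $\Box(Uw_\la)\equiv0$.

\emph{Step 4. The new constants.} Put $c_\la'=Cc^0_\la+\ve^{1/4}c_\la$ with $C$ large. It satisfies \eqref{env1} if $C_0$ is large and $\ve$ is small. Let $f=\la\eta_<w_\la/c'_\la$ and $\psi=Uf$. We have $\|[\Box,\eta_<]Uw_\la\|\le Cc^0_\la$. Hence
\[
\|\psi\|\le1,\qquad\|f\|_S+\|\psi\|_S\ls\ve^{-1/4},\qquad|\w{\Box\psi,\phi}|\le\la\big(\|\phi\|+O(\ve^{3/4})\|\phi\|_Y\big).
\]
So $\psi$ is almost free. Now write
\[
\la P_\la v/c'_\la=U^T\psi+(I-U^TU)f+\la(P_\la v-\eta_<w_\la)/c'_\la.
\]
Since $v=\eta(w^\infty-\bar u)$, the usual commutator estimate bounds the $L^2$ norm of the last term by $C/\la$. So it is at most $C$ times an atom. By \eqref{UU} the middle term has $S$ norm $O(\ve^{3/4})$. All three terms have $Y$ norm $O(\ve^{-1/4})$. By \eqref{SY}, the middle term therefore contributes $O(\ve^{1/2})$ to each quantity in (BA$_{n+1}$).

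For the first term, $\mu(\|U_\mu\|_X+N(U_\mu,\psi))$ has $\ell^2$ norm $O(\ve^{3/4})\le1$, and the partial sums of $U$ have operator norm at most $2$. So Lemma \ref{l:clo}(b) holds with constants independent of $C_0$. With Lemma \ref{l:lin} it gives
\[
\|U^T\psi\|_X\le C,\qquad N(h,U^T\psi)\le C\big(N(h,\psi)+\|h\|_0\big)\quad\text{for every wave }h.
\]
Apply this in each argument of $N$ in turn, and then apply Lemma \ref{l:lin}. All quantities in (BA$_{n+1}$) are bounded by a constant independent of $C_0$. This closes the induction.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}\label{s53}

Let $\|\varphi\|_{C^{20}}\le1$. Every local solution has some level, so Lemma \ref{l:BA} and Step 1 of its proof provide $w\in\cA$. By \eqref{trunc} and the embedding $H^1\subset L^6$, replacing $u$ by $w$ in \eqref{local} costs $O(2^{-9L/10}D^3)$. This is at most $\ve^2D^2$ for large $L$.

Expand $|\p_tw|^2$ into the products $\p_tw_\nu\cdot\p_tw_\la$ with $\nu\le\la$. In each of them replace $\varphi$ by $P_{\ll\la}\varphi$. After integration by parts in $t$, the error is $O(\la^{-5}c_\nu c_\la\|Q(w,w)\|_{L^1})$. These errors sum to $O(\ve^2D^2)$. Now apply Lemma \ref{l:R}(b) with $j=1$, $h=\p_tw_\nu$ and $\phi=P_{\ll\la}\varphi\,\p_tw_\la$. The total is at most a constant times
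\[
\sum_{\nu\le\la}\la\nu\ve\big(c_\la\log^3(2+\la/\nu)+\ve\mathbf 1_{\nu\approx\la}\big)c_\nu c_\la\ls\ve^2\sum_\la\la^2c_\la^2\ls\ve^2D^2.
\]
Since $C_0$ is absolute, this proves \eqref{local}.\qed

\subsection{Proof of Theorem \ref{thm1}}\label{s54}

Dilate $\cK$ as in Section \ref{s21}, and take $\ve_0=c\ve$ with $c$ small. Let $u$ be the maximal solution, defined on $[0,T_*)$. Spatial norms are now taken over $\cK$.

\emph{Step 1. Higher energies.} Put
\[
\cE(t)=E+\frac12\int_\cK\big(|\p u_t|^2+Q_0(u,u)|u_t|^2\big)dx.
\]
Differentiate \eqref{WM} in $t$, multiply by $u_{tt}$, and use $u\cdot u_{tt}=-|u_t|^2$. This gives
\begin{equation}\label{dE}
\cE'=\frac32\int_\cK\p_tQ_0(u,u)\,|u_t|^2dx.
\end{equation}
We have the elliptic estimate $\|\nabla^2u\|_{L^2}\ls\|\Delta u\|_{L^2}+\|\nabla u\|_{L^2}$ and the Gagliardo--Nirenberg inequalities
\[
\|\p u\|_{L^4}^2\ls\ve\|\p u\|_{H^1},\qquad\|\p u\|^3_{L^6}\ls\ve\|\p u\|_{H^1}^2.
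\]
For small $\ve$ they yield
\begin{equation}\label{crude}
\cE\approx\|\p u\|_{L^2}^2+\|\p^2u\|_{L^2}^2,\qquad|\cE'|\ls\ve\cE^{3/2}.
\end{equation}

Let $\cM(T)=\sup_{[0,T]}\cE^{1/2}$ and $H=\sum_{j=1}^3\|\p^ju\|_{L^2}$. Differentiate \eqref{WM} twice in $t$ and use $u\cdot u_{ttt}=-3u_t\cdot u_{tt}$. On $[0,T]$,
\[
\frac d{dt}\|\p u_{tt}\|^2_{L^2}\ls\int_\cK\big(|\p u|^2|\p^2u||\p^3u|+|\p u||\p^2u|^3\big)dx\ls\cM(T)^{5/2}H^{3/2}.
\]
Elliptic regularity gives $H\ls\|\p u_{tt}\|_{L^2}+(1+\cM(T))^3$. Hence
\begin{equation}\label{H3}
\sup_{[0,T]}H\ls H(0)+(1+T)^2(1+\cM(T))^5.
\end{equation}
So it is enough to bound $\cM$.

\emph{Step 2. One time step.} Let $s_0=\min\{10^{-3},T_*/4\}$. Suppose that $3s_0\le T<T_*$ and
\[
\Lambda:=\cE(T)^{1/2}=\cM(T)\ge\Lambda_0+H(0)+T,
\]
where $\Lambda_0$ is large in terms of $\ve$ and $s_0$. Then $H\le\Lambda^8$ on $[0,T]$ by \eqref{H3}. Take $L=\lceil100\log_2\Lambda\rceil$.

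Let $r\le1/L$ be dyadic, with $[t_0-4r,t_0+4r]\subset[0,T]$. In every reflected boundary chart and every interior disc, $u((t_0,x_0)+r\,\cdot)$ is constant or is a local solution. By the Schwarz reflection principle, these charts form a smooth atlas of the double of $\cK$. The density in \eqref{dE} is invariant under conformal changes of coordinates and under the reflection. Sum \eqref{local} over a partition of unity at scale $r$ on the double. For every bump function $\varphi(t)$ adapted to $|t-t_0|\le r/2$ we obtain
\begin{equation}\label{step}
\Big|\int\varphi\,\cE'dt\Big|\ls\frac{\ve^2}r\int_{|t-t_0|\le4r}(\cE+r^{-2})\,dt.
\end{equation}

\emph{Step 3. Summation of the steps.} Put $s=T-t$ and $\sigma(s)=se^{Ls}$. Let $\varphi_0(s)$ be a cutoff that increases from $0$ to $1$ on $[1/\Lambda,2/\Lambda]$ and decreases to $0$ on $[s_0,2s_0]$. Decompose $\varphi_0\sigma$ into bumps of length $r$, where $r$ is a small multiple of $\min\{s,1/L\}\approx\sigma/\sigma'$. By \eqref{step},
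\[
\int(\varphi_0\sigma)'\cE\,ds=\int\varphi_0\sigma\,\cE'dt\ls\ve^2\int_{1/(2\Lambda)}^{3s_0}\sigma'\,(\cE+s^{-2}+L^2)\,ds.
\]
On the right, the term with $\cE$ on $2/\Lambda\le s\le s_0$ is absorbed by the left side. For $s\le2/\Lambda$ we use $\cE\le\Lambda^2$, and for $s\ge s_0$ we use $\cE\le\cM(T-s_0)^2$. Since $L^2e^{3Ls_0}\ls\Lambda^{1/2}$, we get
\[
\int_{2/\Lambda}^{s_0}\sigma'\cE\,ds\ls\ve^2\Lambda+\Lambda^{1/2}\cM(T-s_0)^2.
\]
By \eqref{crude}, $\cE\ge\Lambda^2/2$ for $s\le3/\Lambda$. So the left side is at least $\Lambda/2$. For small $\ve$ it follows that $\Lambda\ls\cM(T-s_0)^4$.

Apply this at a time where $\cE$ attains its maximum on $[0,T]$. For all $T\in[3s_0,T_*)$ we obtain
\[
\cM(T)\le\cM(3s_0)+\Lambda_0+H(0)+T+C\cM(T-s_0)^4.
\]
By iteration, $\cM(T)\le\exp(Ce^{CT})$. By \eqref{H3} the same bound holds for $H$, and hence for $\|\p u\|_{L^\infty}$. Therefore $T_*=\infty$ and \eqref{growth} holds.\qed

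\end{document}
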